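\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{observation}[equation]{Observation}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\dc}{\mathsf{dc}}
\newcommand{\bdc}{\overline{\mathsf{dc}}}
\newcommand{\abp}{\mathsf{abp}}
\newcommand{\vc}{\mathsf{vc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}

\title{Minimizing Algebraic Circuits and Determinants is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
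\maketitle

\begin{abstract}
We show that the algebraic minimum circuit size problem is $\NP$-hard. Over every field, given the coefficients of a cubic form, it is $\NP$-hard to compute its circuit size, its formula size, its algebraic branching program (ABP) size, or its determinantal complexity. For the last two, even approximation within a factor of $\sqrt2-\eps$ is $\NP$-hard.

We also show that border determinantal complexity over $\C$ is $\NP$-hard to approximate within a factor of $1.06$ for forms of degree $5$. In particular, it is $\NP$-hard to test membership in the orbit closure of the determinant.

Hardness was known for restricted models, such as tensor rank \cite{Has90}, but to our knowledge not for any of these general ones. Our starting point is the way Chatterjee, Kumar and Volk \cite{CKV23} turn a determinant into an ABP, by expanding it around the origin and comparing homogeneous components. For suitable cubics this comparison loses nothing, and it also applies to circuits.
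\end{abstract}

\section{Introduction}
\label{sec:intro}

\subsection{Computing the Complexity of a Function}

One way to measure our understanding of a model of computation is to ask how hard it is to find the best program for a given function. For Boolean circuits and truth tables this is the minimum circuit size problem \cite{KC00}, whose $\NP$-hardness has been pursued for decades. Hardness was established, under randomized reductions, for variants such as multi-output functions \cite{ILO20} and partial functions \cite{Hir22}.

The obstacle is that a reduction has to prove a lower bound. On a negative instance it must rule out all circuits of the target size, including those that ignore the intended structure. Moreover, this lower bound has to exceed the size of the circuit that a positive instance provides. Lower bounds that lose a constant factor are rarely good enough.

\subsection{Algebraic Circuits}

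In the algebraic version of the problem we are given the coefficients of a polynomial and an integer $s$, and we ask whether the polynomial has an algebraic circuit of size $s$. Several restricted versions are known to be $\NP$-hard. H\r{a}stad \cite{Has90} proved this for tensor rank and Shitov \cite{Shi16} for Waring rank, both of which concern special circuits of depth three. More recent results treat sparse polynomials under a change of variables \cite{BDSS24} and read-once oblivious branching programs \cite{BDGT24}.

These results do not carry over to general circuits. The tensor rank of a trilinear form, for instance, determines the number of multiplications needed to compute it only up to a constant factor, and this factor swallows the gap in the known reductions. We know of no earlier proof of $\NP$-hardness for general circuits, formulas or ABPs computing a single polynomial.

\subsection{Determinantal Complexity}

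The determinantal complexity $\dc(f)$ is the least $s$ such that $f$ is the determinant of an $s\times s$ matrix of affine functions \cite{Val79}. Allowing limits of such determinants gives the border determinantal complexity $\bdc(f)$. Deciding whether $\bdc(f)\le s$ amounts to testing whether a padding of $f$ lies in the orbit closure of $\Det_s$, the variety at the center of geometric complexity theory \cite{MS01}.

Lower bounds for these measures have recently improved a great deal \cite{She26,KV26,Ope26}, but much less is known about computing them. Kayal \cite{Kay12} showed that it is $\NP$-hard to decide whether one polynomial is an affine projection of another. Bl\"aser, Ikenmeyer, Lysikov, Pandey and Schreyer \cite{BILPS21} showed that orbit closure containment is $\NP$-hard, and so is slice rank. In these reductions the projected polynomial, or the orbit, is chosen to suit the reduction and is not the determinant.

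\subsection{Our Contributions}

We prove $\NP$-hardness for all of the general models above. The reductions are deterministic. They produce forms of constant degree with $0/1$ coefficients, so it does not matter whether the input lists all coefficients or only the non-zero ones.

\begin{theorem}[Informal]
\label{thm:intro:circuits}
Over every field, it is $\NP$-hard to compute the circuit size, the formula size, or the multiplicative complexity of a cubic form, and even to approximate them within some constant factor.
\end{theorem}

This is Corollary~\ref{cor:circuits} in Section~\ref{sec:circuits}. It follows from an exact formula. If $G$ has $m$ edges and vertex cover number $\vc(G)$, then the smallest circuit for $\sum_{uv\in E(G)}y_{uv}x_ux_v$ has exactly $2m+\vc(G)-1$ gates.

For determinants and ABPs we get a much larger gap.

\begin{theorem}[Informal]
\label{thm:intro:dc}
Over every field, it is $\NP$-hard to compute the determinantal complexity or the ABP size of a cubic form. It is $\NP$-hard to approximate them within $\sqrt2-\eps$, and within $2-\eps$ if the Unique Games Conjecture holds.
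\end{theorem}

The two parts are Corollary~\ref{cor:dc} in Section~\ref{sec:dc} and Corollary~\ref{cor:gap} in Section~\ref{sec:gap}.

\begin{theorem}[Informal]
\label{thm:intro:border}
Given a form $g$ of degree $5$ over $\C$ and an integer $s$, it is $\NP$-hard to distinguish $\dc(g)\le s$ from $\bdc(g)>1.06s$. Hence membership in the orbit closure of the determinant is $\NP$-hard.
\end{theorem}

This is Corollary~\ref{cor:border} in Section~\ref{sec:border}.

We now describe the main idea. Chatterjee, Kumar and Volk \cite{CKV23} bring the constant part of a determinantal representation to diagonal form, expand the Schur complement as a power series, and observe that its lowest non-zero component is the polynomial being represented. For a cubic $f$ and a representation of size $s$ whose constant part has corank one, this gives two identities,
\[
f=-BDC\qquad\text{and}\qquad BC=0,
\]
where $B$ is a row, $C$ is a column and $D$ is a square matrix of linear forms. The first identity is the ABP they were looking for. The second implies that the entries of $B$ and $C$ span a space of dimension at most $s-1$, as Alper, Bogart and Velasco \cite{ABV17} noticed in their lower bound through the singular locus. Together they place $f$ in the square of an ideal generated by $s-1$ linear forms.

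We use the fact that finding such an ideal is a covering problem, and we build cubics for which the resulting lower bound is exact. We then compare the same two homogeneous components in a circuit. This yields an ideal with one generator per multiplication, and Pan's substitution method \cite{Pan66} lets us control which generators it has. The border result needs a different lower bound, which is weaker by a constant factor. We absorb that loss into the inapproximability of vertex cover.

All of our hard instances have complexity at most linear in their number of variables. The results therefore imply no super-linear lower bounds, and they say nothing about Boolean circuits.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $\F$ is an arbitrary field unless stated otherwise. A \emph{form} is a homogeneous polynomial.

\subsection{Linear Ideals}

A \emph{linear ideal} is an ideal generated by linear forms, and its \emph{rank} is the dimension of their span. Such an ideal $I$ is prime and homogeneous. Its zero set $L$ is a subspace whose codimension is the rank of $I$. A polynomial lies in $I$ exactly when its restriction to $L$ is the zero polynomial, and we then say that it \emph{vanishes} on $L$. If $f\in I^2$, then all first order partial derivatives of $f$ lie in $I$.

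\begin{definition}
For a polynomial or a family of polynomials $Q$ without constant terms, $\tau(Q)$ is the least rank of a linear ideal containing $Q$.
\end{definition}

Setting variables to zero cannot increase $\tau$. The following link with graphs is standard; see \cite{BCGQS21} for a version with alternating forms.

\begin{observation}
\label{obs:cover}
For every graph $G$, $\tau(\{x_ux_v:uv\in E(G)\})=\vc(G)$.
\end{observation}

\begin{proof}
The variables of a vertex cover generate a suitable ideal. Conversely, a prime ideal that contains $x_ux_v$ contains $x_u$ or $x_v$. So the variables in a suitable linear ideal form a vertex cover, and their number is at most its rank.
\end{proof}

\begin{lemma}
\label{lem:isotropic}
If $a_1,b_1,\ldots,a_t,b_t$ are linear forms with $\sum_i a_ib_i=0$, then they span a space of dimension at most $t$.
\end{lemma}

\begin{proof}
Let $U\subseteq\F^{2t}$ be the image of the linear map $(a_1,b_1,\ldots,a_t,b_t)$. Its dimension is that of the span. The quadratic form $\sum_i u_iv_i$ vanishes on $U$. Hence $U\subseteq U^\perp$ with respect to the bilinear form $\sum_i(u_iv_i'+u_i'v_i)$, which is non-degenerate in every characteristic.
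\end{proof}

We will repeatedly use that for a subspace $L\subseteq X\oplus Y$, with $\pi$ the projection to $X$,
\begin{equation}
\label{eq:split}
\codim L=\codim_X\pi(L)+\codim_Y(L\cap Y).
\end{equation}

\subsection{Models of Computation}

A \emph{circuit} has variables and field elements as inputs, and addition and multiplication gates of fan-in two. Its \emph{size} is the number of these gates. Our lower bounds allow wires to multiply by scalars for free, and our upper bound for circuits uses no scalars. A \emph{formula} is a circuit in which every gate has fan-out at most one. A multiplication is \emph{non-scalar} if neither of its inputs is constant. The \emph{multiplicative complexity} of $f$ is the least number of non-scalar multiplications in a circuit for $f$.

As in \cite{CKV23}, an \emph{ABP} for $f$ is an expression $f=b^TM_1\cdots M_kc$, where all entries are affine functions and $M_i$ is a $w_{i-1}\times w_i$ matrix. Its size is $w_0+\cdots+w_k$, and $\abp(f)$ is the least possible size.

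We use the Schur complement formula
\begin{equation}
\label{eq:schur}
\Det\begin{pmatrix}A&B\\C&E\end{pmatrix}=\Det(E)\cdot\Det(A-BE^{-1}C),
\end{equation}
valid when $E$ is invertible. Given an ABP, take $A=0$ and $E=\mathrm{Id}-D$, where $D$ has $M_1,\ldots,M_k$ on its block superdiagonal. Let $B$ be $-b^T$ in the first block and let $C$ be $c$ in the last block, both zero elsewhere. This gives the well-known inequality
\begin{equation}
\label{eq:dc-abp}
\dc(f)\le\abp(f)+1.
\end{equation}

Over $\C$, we write $\bdc(f)\le s$ if $f$ is a coefficientwise limit of polynomials of determinantal complexity at most $s$. If $f$ is a form of degree $d\le s$ in fewer than $s^2$ variables and $x_0$ is a new variable, this is equivalent to $x_0^{s-d}f\in\overline{\mathrm{GL}_{s^2}\cdot\Det_s}$. One direction follows by homogenizing the matrices, and the other by setting $x_0=1$.

\subsection{Vertex Cover}

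We say that a quantity is $\NP$-hard to \emph{approximate within $\gamma$} if, given an instance and an integer $k\ge1$, it is $\NP$-hard to distinguish value at most $k$ from value greater than $\gamma k$.

\begin{fact}
\label{fact:vc}
Computing $\vc(G)$ is $\NP$-hard \cite{Kar72}. Furthermore, it is $\NP$-hard to approximate $\vc(G)$
\begin{enumerate}
\item within $1+\delta$, for some $\delta>0$, on graphs of maximum degree $3$ \cite{AK00};
\item within every constant $\gamma<\sqrt2$ \cite{KMS17,DKKMS18,KMS23};
\item within every constant $\gamma<2$, assuming the Unique Games Conjecture \cite{KR08}.
\end{enumerate}
\end{fact}

\section{Determinantal Complexity of Cubic Forms}
\label{sec:dc}

Let $Q=(q_1,\ldots,q_m)$ be quadratic forms in $x_1,\ldots,x_n$. For an integer $R$, introduce new variables $y_e,z_j,w_{ej}$ and define
\[
F_{Q,R}=\sum_{e=1}^m y_e\Big(q_e(x)+\sum_{j=1}^R z_jw_{ej}\Big).
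\]
The terms $y_ez_jw_{ej}$ are there to force an optimal representation to pay for every $y_e$.

\begin{theorem}
\label{thm:dc}
Let $m,R\ge5$ and $F=F_{Q,R}$. Then
\[
\tau(Q)\le\dc(F)-1\le\abp(F)\le\tau(Q)+R+m.
\]
If $R\ge m+n$, then the last three quantities are equal.
\end{theorem}

Taking $Q$ from Observation~\ref{obs:cover} and $R=m+n$, we obtain:

\begin{corollary}
\label{cor:dc}
Over every field, computing $\dc(f)$ or $\abp(f)$ for a cubic form $f$ is $\NP$-hard.
\end{corollary}

The lower bound rests on the next lemma. Its proof is the expansion of \cite{CKV23} in degree three, followed by the dimension count of \cite{ABV17}. The hypothesis on $\tau(f)$ plays the role of von zur Gathen's condition on the singular locus \cite{vzG87}.

\begin{lemma}
\label{lem:square}
Let $f$ be a cubic form with $\tau(f)\ge5$. Then $f\in I^2$ for a linear ideal $I$ of rank at most $\dc(f)-1$.
\end{lemma}

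\begin{proof}
Let $M$ be a representation of size $s=\dc(f)$, and let $r$ be the corank of $M(0)$. Since $f(0)=0$, we have $r\ge1$. After constant row and column operations, which only rescale $f$, we may assume that
\[
M=\begin{pmatrix}A&B\\C&\mathrm{Id}-D\end{pmatrix},
\]
where $A$ is $r\times r$ and the entries of $A,B,C,D$ are linear forms. By \eqref{eq:schur}, in the ring of formal power series,
\[
f=\Det(\mathrm{Id}-D)\cdot\Det(A-BC-BDC-BD^2C-\cdots).
\]
The first factor has constant term $1$. So the second factor equals $f$ plus terms of degree at least $4$. Its matrix has no constant terms, and hence $r\le3$.

If $r=3$, then $f=\Det(A)$ lies in the ideal of the first row of $A$. If $r=2$, then every cubic term of the second factor contains an entry of $A$. In both cases $\tau(f)\le4$, which is excluded.

Thus $r=1$, and the components of degrees $2$ and $3$ give $BC=0$ and $f=-BDC$. Let $I$ be generated by the entries of $B$ and $C$. Then $f\in I^2$, and $I$ has rank at most $s-1$ by Lemma~\ref{lem:isotropic}.
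\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dc}]
Take $\tau(Q)$ linear forms generating an ideal that contains $Q$, and append $z_1,\ldots,z_R$ to get a vector $b$. Then $F=b^TM_1y$ for a matrix $M_1$ of linear forms. This proves the last inequality, and the middle one is \eqref{eq:dc-abp}.

Next we check that $\tau(F)\ge5$. Setting variables to zero turns $F$ into $P=\sum_{e=1}^5y_ez_ew_{ee}$. Suppose that $P=\sum_{i=1}^4\ell_ih_i$ with linear forms $\ell_i$ and quadratic forms $h_i$. Then all partial derivatives of $P$ vanish on the common zeros of the $\ell_i$ and $h_i$, which have codimension at most $8$ over $\overline\F$. But the partial derivatives vanish only where two variables in each of the five monomials are zero, and this set has codimension $10$.

By Lemma~\ref{lem:square}, there is a linear ideal $I$ of rank at most $\dc(F)-1$ containing the derivatives
\[
\tilde q_e=q_e+\sum_jz_jw_{ej},\qquad \sum_ey_ew_{ej},\qquad y_ez_j
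\]
for all $e$ and $j$. Setting $y,z,w$ to zero shows that $\tau(Q)\le\dc(F)-1$.

Now suppose that $R\ge m+n$, and let $L$ be the zero set of $I$. We must show that $\codim L\ge\tau(Q)+R+m$. Let $L'$ be the projection of $L$ to the coordinates $(x,y,z)$, and let $L_w$ be the subspace of $L$ on which $x,y,z$ are zero. By \eqref{eq:split}, $\codim L=\codim L'+\codim L_w$.

Assume first that some $y_e$ is not in $I$. As $I$ is prime, it contains every $z_j$, so $\codim L'\ge R$. Choose $v\in L$ with $y(v)\ne0$. For $\omega\in L_w$, evaluating $\sum_ey_ew_{ej}$ at $v$ and at $v+\omega$ gives $\sum_ey_e(v)w_{ej}(\omega)=0$ for every $j$. These are $R$ independent conditions on $\omega$. Hence $\codim L\ge2R\ge R+m+\tau(Q)$, because $\tau(Q)\le n$.

Assume next that every $y_e$ is in $I$. Let $\rho$ be the dimension of the projection of $L$ to the coordinates $z$. For $v\in L$ and $\omega\in L_w$, evaluating $\tilde q_1$ at $v$ and at $v+\omega$ gives $\sum_jz_j(v)w_{1j}(\omega)=0$. So $\codim L_w\ge\rho$. On the other hand, $L'\cap\{z=0\}$ is a subspace of the $x$-space, of dimension $\dim L'-\rho$, on which all the $q_e$ vanish. Therefore $\dim L'\le n-\tau(Q)+\rho$, that is, $\codim L'\ge\tau(Q)+R+m-\rho$. Adding the two bounds finishes the proof.
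\end{proof}

Since $\tau(Q)<n$ exactly when $Q$ has a non-zero common root in $\F^n$, the theorem also shows that computing $\dc$ over $\F$ is at least as hard as deciding whether such a root exists.

\section{Circuits and Formulas}
\label{sec:circuits}

We now carry the same comparison over to circuits. For a graph $G$, let
\[
f_G=\sum_{uv\in E(G)}y_{uv}x_ux_v.
\]

\begin{theorem}
\label{thm:circuits}
Let $G$ have $m\ge1$ edges. Over every field, every circuit for $f_G$ has at least $m+\vc(G)$ non-scalar multiplications and at least $m-1$ additions. There is a formula for $f_G$ with exactly these gates and no others.
\end{theorem}

\begin{corollary}
\label{cor:circuits}
There is $\delta'>0$ such that, over every field, the circuit size, the formula size and the multiplicative complexity of cubic forms are $\NP$-hard to approximate within $1+\delta'$.
\end{corollary}

\begin{proof}
Let $(G,k)$ be an instance from the first item of Fact~\ref{fact:vc}. We may assume that $1\le m\le3k$, since otherwise the answer is evident. The circuit size and the formula size of $f_G$ are $2m+\vc(G)-1$, and its multiplicative complexity is $m+\vc(G)$. The thresholds $2m+k-1$ and $m+k$ are at most $7k$, and negative instances exceed them by more than $\delta k$. So $\delta'=\delta/7$ works.
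\end{proof}

The main step is the following analog of Lemma~\ref{lem:square}.

\begin{lemma}
\label{lem:mult}
Let $Q=(q_1,\ldots,q_m)$ be linearly independent quadratic forms in $x$. Then the multiplicative complexity of $f=\sum_ey_eq_e(x)$ is at least $m+\tau(Q)$.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_s$ be the non-scalar products of a circuit for $f$, in topological order. Each factor of $g_k$ is an affine combination of the variables and of earlier products. Removing the constant terms from the two factors changes $g_k$ by such a combination. So we may assume that
\[
g_k=A_kB_k,\qquad A_k=a_k+\sum_{j<k}\mu_{kj}g_j,\qquad B_k=b_k+\sum_{j<k}\nu_{kj}g_j,
\]
with linear forms $a_k,b_k$ and scalars $\mu_{kj},\nu_{kj}$. Neither $f$ nor any $g_k$ has terms of degree below $2$, so $f=\sum_k\lambda_kg_k$ for some scalars $\lambda_k$. Let $K=\{k:\lambda_k\ne0\}$. The components of degrees $2$ and $3$ give
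\begin{equation}
\label{eq:components}
\sum_{k\in K}\lambda_ka_kb_k=0,\qquad
f=\sum_{k\in K}\lambda_k\sum_{j<k}(\nu_{kj}a_k+\mu_{kj}b_k)\,a_jb_j.
\end{equation}

We next decide which factor of each product is called $A_k$, following the substitution method \cite{Pan66}. For a linear form $a$, let $a^y$ be its part in the variables $y$. Going through $k=1,\ldots,s$, call $k$ \emph{active} if $a_k^y$ or $b_k^y$ is outside the span of the forms $a_j^y$ with $j<k$ active. In that case, swap the two factors if necessary so that $a_k^y$ is outside this span.

We claim that the forms $a_k^y$, for active $k$, span all linear forms in $y$. Fix a value $\xi\in\overline\F^n$ for $x$. We construct non-empty affine subspaces $\overline\F^m=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_s$ such that $g_1,\ldots,g_k$ are constant on $\{\xi\}\times Y_k$, and $Y_k$ is defined by fixing the values of $a_j^y$ for the active $j\le k$.
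\begin{itemize}
\item If $k$ is not active, then $A_k$ and $B_k$ are already constant on $\{\xi\}\times Y_{k-1}$. Put $Y_k=Y_{k-1}$.
\item If $k$ is active, then on this set $A_k$ equals $a_k^y$ plus a constant, and is not constant. Let $Y_k$ be the part of $Y_{k-1}$ where $A_k=0$. There $g_k=0$.
\end{itemize}
It follows that $f$ is constant on $\{\xi\}\times Y_s$. Let $\eta$ be a common zero of the active forms $a_k^y$. Translation by $\eta$ preserves $Y_s$, so $\sum_e\eta_eq_e(\xi)=0$. This holds for every $\xi$, and the $q_e$ are linearly independent. Hence $\eta=0$, which proves the claim.

Let $I$ be generated by $a_1,\ldots,a_s$ and by the $b_k$ with $k\in K$. By the first identity in \eqref{eq:components} and Lemma~\ref{lem:isotropic}, the generators with index in $K$ span a space of dimension at most $|K|$. So $I$ has rank at most $s$. By the second identity, $f\in I^2$, and thus $q_e=\partial f/\partial y_e\in I$ for every $e$.

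By the claim, $I$ is generated by $m$ forms $y_e-\ell_e(x)$ together with at most $s-m$ linear forms in $x$ alone. Substituting $\ell_e(x)$ for $y_e$ shows that the latter forms generate an ideal containing $Q$. Therefore $\tau(Q)\le s-m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
The bound on multiplications follows from Lemma~\ref{lem:mult} and Observation~\ref{obs:cover}.

For additions we use a classical homogeneity argument (cf.\ \cite{Kir72}). Suppose that the circuit has $t$ additions, and assign real weights to the variables. Give constants weight $0$, give a product the sum of the weights of its inputs, and give a sum the weight of its first input. Requiring the two inputs of each addition to have equal weight imposes $t$ linear conditions on the weights of the variables. Under these conditions, every monomial computed at a gate has the weight of that gate. So the differences between the exponent vectors of $f_G$ are orthogonal to a subspace of codimension at most $t$. Each monomial of $f_G$ has its own variable $y_{uv}$, so these differences span a space of dimension $m-1$. Hence $t\ge m-1$.

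For the upper bound, let $S$ be a minimum vertex cover, and assign every edge to one of its endpoints in $S$. By minimality, every $u\in S$ receives an edge. Then
\[
f_G=\sum_{u\in S}x_u\Big(\sum_{uv\text{ assigned to }u}y_{uv}x_v\Big)
\]
is a formula with $m+|S|$ multiplications and $m-1$ additions.
\end{proof}

\section{Hardness of Approximation for Determinants and ABPs}
\label{sec:gap}

The additive term $R+m$ in Theorem~\ref{thm:dc} dilutes any gap in $\tau(Q)$. To make it negligible, we replace each vertex by many variables while using comparatively few quadratic forms.

For the rest of the paper, fix a constant $0<\eps<1/2$ and a graph $G$ on the vertex set $\{0,\ldots,n-1\}$ with at least one edge. Let $p$ be the least prime with $p\ge48n^2/\eps^2$, and put $N=p^3$. Note that $N$ is polynomial in $n$.

\begin{theorem}
\label{thm:gap}
One can compute in polynomial time a cubic form $F$ with $0/1$ coefficients such that, over every field, both $\dc(F)$ and $\abp(F)$ lie between $(1-\eps)N\vc(G)$ and $(1+\eps)N\vc(G)$.
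\end{theorem}

As $\eps$ is arbitrary, Fact~\ref{fact:vc} gives:

\begin{corollary}
\label{cor:gap}
Over every field, $\dc$ and $\abp$ of cubic forms are $\NP$-hard to approximate within every constant $\gamma<\sqrt2$, and within every constant $\gamma<2$ under the Unique Games Conjecture.
\end{corollary}

We now define the quadratic forms. For each vertex $v$ and each $i\in\{0,\ldots,p-1\}^3$, take a variable $x_{v,i}$. Let
\[
S=\{(\alpha,\beta,\alpha\beta):\alpha,\beta\in\F_p\}\subseteq\F_p^3.
\]
For each edge $uv$ and each $l\in\{0,\ldots,2p-2\}^3$ whose reduction modulo $p$ lies in $S$, put
\[
q_{uv,l}=\sum_{i+j=l}x_{u,i}\,x_{v,j},
\]
where $i+j$ is computed in $\mathbb{Z}^3$. Let $Q$ be the family of all these forms. Each point of $S$ has at most $8$ lifts $l$, so
\begin{equation}
\label{eq:Qsize}
p^2\le|Q|\le4n^2p^2\le\eps N/12.
\end{equation}
The $N\vc(G)$ variables that belong to a minimum vertex cover generate an ideal containing $Q$. The next lemma is a robust converse. Its leading term argument is in the spirit of the work of Sawin and Tao on slice rank \cite{ST16}, and of the passage from monotone expanders to dimension expanders \cite{DS11}.

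\begin{lemma}
\label{lem:gadget}
Let $W$ be a subspace of $\F^{nN}$. If the restrictions to $W$ of the forms in $Q$ span a space of dimension less than $\eps p^2/2$, then $\codim W\ge(1-\eps)N\vc(G)$.
\end{lemma}

\begin{proof}
Give $x_{v,i}$ the weight $n(i_1+2pi_2+4p^2i_3)+v$. Different variables have different weights. All monomials of $q_{uv,l}$ have the same weight, and for a fixed edge this weight determines $l$.

By Gaussian elimination, $W$ is defined by $\codim W$ equations, each of which expresses a different \emph{pivot} variable as a combination of \emph{free} variables of smaller weight. Restricting to $W$ means making these substitutions. So the restriction of $q_{uv,l}$ is the sum of its monomials in two free variables, plus terms of smaller weight. Say that $q_{uv,l}$ \emph{survives} if it has a monomial in two free variables. For a fixed edge, the restrictions of the surviving forms have different top weights, and are therefore linearly independent.

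Let $A_v$ be the set of $i$ for which $x_{v,i}$ is free. Suppose that an edge $uv$ has $|A_u|,|A_v|\ge\eps N$. The sum of a non-trivial character of $\F_p^3$ over $S$ has absolute value $0$ or $p$, as one sees by summing over $\beta$ first. By Fourier inversion, Cauchy--Schwarz and Parseval, the number of pairs $(i,j)\in A_u\times A_v$ with $i+j\bmod p\in S$ is therefore at least
\[
\frac{|A_u||A_v|}{p}-p\sqrt{|A_u||A_v|}\ \ge\ \frac{|A_u||A_v|}{2p}.
\]
The last step uses $\sqrt{|A_u||A_v|}\ge\eps p^3\ge2p^2$. Each value of $l$ accounts for at most $|A_u|$ of these pairs. Thus at least $|A_v|/(2p)\ge\eps p^2/2$ forms survive, contrary to the hypothesis.

Hence the vertices with $|A_v|<\eps N$ form a vertex cover. Each of them has more than $(1-\eps)N$ pivot variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Lemma~\ref{lem:gadget} and the remark before it give $(1-\eps)N\vc(G)\le\tau(Q)\le N\vc(G)$. Take $F=F_{Q,5}$. By Theorem~\ref{thm:dc}, both $\dc(F)$ and $\abp(F)$ lie between $\tau(Q)$ and $\tau(Q)+|Q|+6$. By \eqref{eq:Qsize}, $|Q|+6\le\eps N$.
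\end{proof}

\section{Border Determinantal Complexity}
\label{sec:border}

In this section $\F=\C$. The proof of Lemma~\ref{lem:square} does not pass to limits, because the low degree components of an approximating determinant need not vanish. We will have to manage with an ideal that contains the polynomial, rather than one whose square does.

For $F_{Q,5}$ this is useless, since it lies in the ideal of the few variables $y_e$. We therefore multiply the forms of $Q$ by a second copy of $Q$. Let $\mathcal{M}$ be a maximal matching in $G$, so that $|\mathcal{M}|\ge\vc(G)/2$, and let
\[
h(x)=\sum_{uv\in\mathcal{M}}\sum_ix_{u,i}x_{v,i}.
\]
Let $x'$ be a disjoint copy of the variables $x$. With new variables $z$ and $t_{qq'}$, define the form of degree $5$
\[
g=z^3\big(h(x)+h(x')\big)+\sum_{q,q'\in Q}t_{qq'}\,q(x)\,q'(x').
\]

\begin{theorem}
\label{thm:border}
We have $(3/2-\eps)N\vc(G)\le\bdc(g)\le\dc(g)\le(2+\eps)N\vc(G)$.
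\end{theorem}

\begin{corollary}
\label{cor:border}
Let $1\le\gamma<3\sqrt2/4$ be a constant. Given a form $g$ of degree $5$ and an integer $s$, it is $\NP$-hard to distinguish $\dc(g)\le s$ from $\bdc(g)>\gamma s$. Under the Unique Games Conjecture, this holds for all $\gamma<3/2$. In particular, deciding whether $x_0^{s-5}g\in\overline{\mathrm{GL}_{s^2}\cdot\Det_s}$ is $\NP$-hard.
\end{corollary}

\begin{proof}
Given a vertex cover instance $(G,k)$ with gap $\gamma_0$, put $s=\lfloor(2+\eps)Nk\rfloor$. Positive instances have $\dc(g)\le s$, and negative instances have $\bdc(g)>\gamma_0\frac{3/2-\eps}{2+\eps}s$. Apply Fact~\ref{fact:vc} with $\eps$ small enough. For the last statement, note that $g$ has $|Q|^2+2nN+1\le2N^2<s^2$ variables.
\end{proof}

That determinantal hypersurfaces contain large linear spaces is well known, and has been used for lower bounds; see \cite{CKW11} and, for recent work, \cite{ALS26}. We prove the version that we need.

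\begin{lemma}
\label{lem:border}
If $f\ne0$ and $f(0)=0$, then $\tau(f)\le\bdc(f)$.
\end{lemma}

\begin{proof}
Let $f=\lim f_i$, where $f_i=\Det(M_i)$ and $M_i$ has size $s=\bdc(f)$. We may assume that $s$ is less than the number of variables. Choose a line through the origin on which $f$ is not identically zero. By Hurwitz's theorem, for large $i$ there are points $p_i$ on this line with $f_i(p_i)=0$ and $p_i\to0$.

Take a non-zero vector $u_i$ in the kernel of $M_i(p_i)$. The equations $M_i(x)u_i=0$ define an affine subspace through $p_i$, of codimension at most $s$, on which $f_i$ vanishes. So there is a linear subspace $L_i$ of codimension $s$ such that $f_i$ vanishes on $p_i+L_i$. The Grassmannian is compact, so a subsequence of the $L_i$ converges to some $L$. By continuity, $f$ vanishes on $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
We start with the upper bound. Let $b$ be the vector consisting of $z$ and the variables $x_{v,i}$ with $v$ in a minimum vertex cover. The $|Q|+2$ quadratic forms $q(x)$, $h(x)$ and $z^2$ lie in the ideal of $b$, so they are the entries of $b^TM_1$ for a matrix $M_1$ of linear forms. Let $b'$ and $M_1'$ be the copies in the variables $x'$. Then
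\[
g=b^TM_1\,\Theta\,M_1'^{\,T}b',
\]
where the entries of $\Theta$ are $t_{qq'}$, $z$ or $0$. This is an ABP of size $2N\vc(G)+2|Q|+6$. The bound follows from \eqref{eq:dc-abp} and \eqref{eq:Qsize}.

For the lower bound, set $z=1$, which cannot increase $\bdc$. By Lemma~\ref{lem:border}, the resulting polynomial vanishes on a subspace $L$ of codimension at most $\bdc(g)$. So do its two homogeneous components,
\[
g_2=h(x)+h(x')\qquad\text{and}\qquad g_5=\sum_{q,q'}t_{qq'}\,q(x)\,q'(x').
\]
Let $W$ be the projection of $L$ to the coordinates $(x,x')$, and let $L_t$ be the subspace of $L$ on which $x$ and $x'$ are zero. By \eqref{eq:split}, $\codim L=\codim W+\codim L_t$. Let $U$ and $U'$ be the spans of the restrictions to $W$ of the forms $q(x)$ and of the forms $q'(x')$, respectively. There are two cases.

Suppose first that $U$ and $U'$ both have dimension at least $\eps p^2/2$. For $\theta\in L_t$ and $v\in L$ we have $g_5(v+\theta)-g_5(v)=0$, which says that $\sum\theta_{qq'}q(x)q'(x')$ vanishes on $W$. Hence $\codim L_t$ is at least the dimension of the span of all products of an element of $U$ and an element of $U'$.

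To bound this dimension, fix coordinates on $W$ and a monomial order. Choose a basis of $U$ with distinct leading monomials, and likewise for $U'$. A monomial of degree $4$ is an ordered product of two monomials of degree $2$ in at most $6$ ways. So the products of basis elements have at least $\dim U\cdot\dim U'/6$ distinct leading monomials, and
\[
\codim L\ge\eps^2p^4/24\ge2n^2N\ge2N\vc(G).
\]

In the remaining case we may assume by symmetry that $\dim U<\eps p^2/2$. By Lemma~\ref{lem:gadget}, the projection of $W$ to the coordinates $x$ has codimension at least $(1-\eps)N\vc(G)$. Since $g_2$ vanishes on $W$, the form $h(x')$ vanishes on $W\cap\{x=0\}$. By Lemma~\ref{lem:isotropic}, the restrictions to this subspace of the $2N|\mathcal{M}|$ variables of $h(x')$ span a space of dimension at most $N|\mathcal{M}|$. So its codimension in the $x'$-space is at least $N|\mathcal{M}|\ge N\vc(G)/2$. By \eqref{eq:split}, $\codim W\ge(3/2-\eps)N\vc(G)$.
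\end{proof}

\section{Open problems}

Several questions remain.

\begin{enumerate}
\item Is determinantal complexity $\NP$-hard to approximate within every constant factor, for forms of a suitable constant degree? Our gaps come from covering quadratic forms, and do not go beyond $2$.
\item Does Corollary~\ref{cor:circuits} extend to border circuit complexity, or to circuits with divisions? The proof of Lemma~\ref{lem:mult} expands the circuit at the origin and needs its quadratic component to vanish exactly.
\item Is border determinantal complexity $\NP$-hard already for cubic forms?
\item Do these problems remain $\NP$-hard for multilinear polynomials in $n$ variables given by all $2^n$ coefficients? This is the closest analog of the Boolean problem, and our reductions use too many variables to address it.
\end{enumerate}

\end{document}
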